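\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand\br{\mathbb R}
\newcommand\id{\mathrm{id}}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\gm{\mathfrak m}
\newcommand\gn{\mathfrak n}
\newcommand\ga{\mathfrak a}
\newcommand\gk{\mathfrak k}
\newcommand\gt{\mathfrak t}
\newcommand\gf{\mathfrak f}
\newcommand\sg{\mathfrak s}
\newcommand\cP{\mathcal P}
\newcommand\cA{\mathcal A}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sym}{sym}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
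\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Convergence of homogeneous Ricci flows on $\br^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/H$ be a homogeneous space diffeomorphic to $\br^n$, and let $g(t)$ be a $G$-invariant Ricci flow on it. B\"ohm and Lafuente showed that the metrics $t^{-1}g(t)$ subconverge to expanding Ricci solitons as $t\to\infty$. We prove that they converge, and that the limit is the same for all invariant initial metrics. No assumption on the structure of $G$ is needed. We also give an algebraic description of the limit. In particular, an invariant expanding soliton, when it exists, attracts all invariant metrics. The proof views the late stages of the flow as deformations by a field of symmetric endomorphisms. The corresponding Einstein extensions show that the flow approaches the left-invariant metrics of a fixed completely solvable group.
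\end{abstract}

\maketitle

\section{Introduction}

Expanding solitons are the expected models for Ricci flows which exist for all time, and homogeneous spaces allow one to test this expectation in every dimension. Throughout the paper, $M=G/H$ is a homogeneous space diffeomorphic to $\br^n$, with base point $o$. The Lie group $G$ is connected and acts effectively, and $H$ is compact. Every $G$-invariant Ricci flow $g(t)$ on $M$ exists for all $t\ge0$ \cite{Laf}. Conjecturally, these are all the simply connected homogeneous flows with this property \cite{BL1}.

B\"ohm and Lafuente \cite{BL1} proved that for any $t_j\to\infty$, a subsequence of $(M,t_j^{-1}g(t_j),o)$ converges to a homogeneous expanding soliton. By their proof of the Alekseevskii Conjecture \cite{BL4}, the limit is a \emph{solvsoliton}: a simply connected solvable Lie group with a left-invariant metric for which $\Ric+c\,\id$ is a derivation, with $c>0$. We include the Euclidean space in this definition.

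This leaves open \emph{whether the limit depends on the sequence $t_j$, or on the initial metric}. Uniqueness of the limit is known in low dimensions \cite{IJL,Lott} and for nilpotent groups \cite{L3,Jab}. The most general result \cite{BL2} covers solvable groups of real type, those in which every non-nilpotent operator $\ad_X$ has an eigenvalue off the imaginary axis. For semisimple $G$, the limits of the so-called awesome metrics are studied in \cite{Ara}. The obstacle in the general case is \emph{algebraic collapse}. The structure constants of the Lie algebra $\g$ of $G$, measured by $t^{-1}g(t)$, may be unbounded although the curvature is bounded. This happens already for the universal cover of $\mathrm{SL}(2,\br)$.

We use terminology from the work of Alekseevsky and Nikolayevsky \cite{AN}, in which the derivation defining a rank one Einstein extension is replaced by a tensor field.

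\begin{definition}[\cite{AN}]
Let $P$ be a field of symmetric endomorphisms on a Riemannian manifold $(N,g)$. The metrics $(e^{sP})^*g=g(e^{sP}\cdot,e^{sP}\cdot)$, $s\in\br$, form the \emph{$P$-deformation} of $g$. The \emph{$P$-extension} is $\br\times N$ with the metric $ds^2+(e^{sP})^*g$.
\end{definition}

By \cite[Theorem~1]{AN}, the extension is Einstein exactly when $P$ is divergence free, has constant eigenvalues, and all the metrics of the deformation have the Ricci operator
\begin{equation}\label{eq:AN}
(\Tr P)P-\Tr(P^2)\,\id .
\end{equation}
When $N$ is a Lie group, such a $P$ need not be a derivation. In the cases treated in \cite[Theorem~6(b)]{AN}, the discrepancy consists of commuting skew-symmetric derivations, and twisting them away gives an isometric group for which $P$ is a derivation.

The rescaled Ricci flow is asymptotically a deformation by $-(\Ric+\frac12\id)$, which need not be close to any derivation of $\g$. We show that it can be untwisted asymptotically, and obtain our main result.

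\begin{theorem}\label{th:main}
Let $M=G/H$ be diffeomorphic to $\br^n$. There is a solvsoliton $S_\infty$ such that, for every $G$-invariant Ricci flow $g(t)$, the manifolds $(M,t^{-1}g(t),o)$ converge to $S_\infty$ in the pointed $C^\infty$ Cheeger--Gromov topology as $t\to\infty$.
\end{theorem}

In Section~\ref{s:lim} we use the Einstein extension of a subsequential limit to derive a sharp inequality for its Killing fields.

In Section~\ref{s:twist} we attach to $G/H$ an $n$-dimensional Lie algebra $\sg_0$, its \emph{real shadow}. It is \emph{completely solvable}, which means that all the operators $\ad_X$ have real spectrum. Let $S_0$ be its simply connected group. We measure the distance between invariant metrics, or between inner products, by $d(g,(e^P)^*g)=(\Tr P^2)^{1/2}$, where $P$ is symmetric.

\begin{theorem}\label{th:twist}
For every $G$-invariant Ricci flow $g(t)$ on $M$ there are $G$-invariant metrics $\bar g(t)$, each isometric to a left-invariant metric on $S_0$, such that $d(g(t),\bar g(t))\to0$ as $t\to\infty$.
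\end{theorem}

In Section~\ref{s:unique} we identify the limit. The group $\mathrm{GL}(n,\br)$ acts on Lie brackets on the Euclidean space $\br^n$ by $h.\mu=h\mu(h^{-1}\cdot,h^{-1}\cdot)$. For $\mu\ne0$, define the symmetric operator $m(\mu)$ by
\[
\Tr(m(\mu)P)=\tfrac{d}{ds}\big|_{s=0}\log|e^{sP}.\mu| \qquad\text{for all symmetric }P .
\]
We use the following uniqueness theorem of geometric invariant theory: \emph{the minimum points of $|m|$ on $\overline{\mathrm{GL}(n,\br).\mu}\setminus\{0\}$ form a single orbit of $\br_+\times\mathrm O(n)$}. See \cite{Ness,GRS} for the complex case, \cite{HSS,BL3} for the real case, and \cite[Theorem~4.2]{BL2} for its use with solvsolitons. We call the Lie algebra given by these minimum points the \emph{optimal degeneration} of $\mu$.

\begin{theorem}\label{th:limit}
If $\sg_0$ is abelian, then $S_\infty$ is the Euclidean space. Otherwise $S_\infty$ is not flat. It is then the solvsoliton with $c=\frac12$ whose Lie algebra is the optimal degeneration of $\sg_0$.
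\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] If $M$ has a $G$-invariant expanding Ricci soliton metric, then $S_\infty$ is homothetic to it.
\item[(b)] The limit $S_\infty$ is flat if and only if $M$ has a flat $G$-invariant metric.
\item[(c)] If $G$ is semisimple, then $S_\infty$ is the product of a Euclidean space and the symmetric space of $\g$ with $\Ric=-\frac12\id$.
\end{enumerate}
\end{corollary}

\begin{example}
Let $G=\br\ltimes\mathbb C^2$, where the generator of $\br$ acts by $\left(\begin{smallmatrix}\mathrm i&1\\0&\mathrm i\end{smallmatrix}\right)$. This group is not of real type. Its real shadow is given by $[e_0,e_1]=e_2$, $[e_0,e_3]=e_4$, and the metric with this orthonormal basis is a soliton. So all left-invariant flows on $G$ converge to a multiple of this nilsoliton.
\end{example}

\begin{remark}
The real shadow is a version of a known construction \cite{AG,GW,Cor,CKL}. Einstein extensions of solvsolitons appear in \cite{L2,HPW}, and limits of algebras of Killing fields in \cite{Heb,BL1}. The last step of our proof is a form of the moment-weight inequality \cite{GRS}.
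\end{remark}

\section{Limits of the flow and their Einstein extensions}\label{s:lim}

\subsection{Limits}
Fix a $G$-invariant Ricci flow, and put $g^u=e^{-u}g(e^u)$ and $D^u=\Ric_{g^u}+\frac12\id$. Then
\begin{equation}\label{eq:flow}
\partial_ug^u=-2g^u(D^u\cdot,\cdot).
\end{equation}
We use two known results.

\smallskip
(A) Every sequence $u_j\to\infty$ has a subsequence along which the families $(M,g^{u_j+s},o)$ converge in the pointed $C^\infty$ topology, locally uniformly in $s$, to a family $(S,g_S^s,o)$. Here $S$ is a simply connected completely solvable group with identity $o$, the metric $g_S=g_S^0$ is left-invariant, and $\Ric+c\,\id$ is a derivation of its Lie algebra $\sg$ for some $c>0$. This combines \cite[Corollary~2]{BL1}, \cite[Corollary~B]{BL4} and \cite[Section~4]{L2}.

\smallskip
(B) Isometric simply connected completely solvable groups with left-invariant metrics have isometrically isomorphic Lie algebras \cite{Ale,GW}.

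\smallskip
We call any $S$ as in (A) \emph{a limit}, and we pass to subsequences without changing notation. By (A), the curvature of $g^u$ and its derivatives are bounded for $u\ge0$. Constants independent of $u$ are denoted by $C$.

Consider a metric Lie algebra with bracket $\mu$, Killing form $B$ and an orthonormal basis $e_i$. Define $\xi$ by $\ip{\xi}{X}=\Tr\ad_X$. By \cite[7.38]{Bes},
\begin{equation}\label{eq:Ric}
\Ric=\cM-\tfrac12B-\sym\ad_\xi,\qquad
\ip{\cM X}{X}=\tfrac14\sum\nolimits_{i,j}\ip{[e_i,e_j]}{X}^2-\tfrac12|\ad_X|^2,
\end{equation}
where $\sym$ denotes the symmetric part. We have $\Tr\cM=-\frac14|\mu|^2$ and $m(\mu)=-\cM/\Tr\cM$. In the completely solvable case $B\ge0$, and so
\begin{equation}\label{eq:scal}
\scal\le-\tfrac14|\mu|^2 .
\end{equation}

Write $f'_+$ for the upper right Dini derivative of a function $f$.

\begin{lemma}\label{l:barrier}
Let $f$ be continuous on $[0,\infty)$, and let $a\in\br\cup\{+\infty\}$. Suppose that every sequence $u_j\to\infty$ with $f(u_j)\to a$ has a subsequence with $\limsup f'_+(u_j)<0$. Then there is no such sequence.
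\end{lemma}

\begin{proof}
Let $a\in\br$. There is $\delta>0$ such that $f'_+(u)\le-\delta$ whenever $u\ge1/\delta$ and $|f(u)-a|\le\delta$. If $|f(u)-a|<\delta$ for some $u\ge1/\delta$, then $f$ decreases to $a-\delta$ in finite time and never exceeds that value again. If $a=+\infty$, then $f'_+<0$ whenever both $u$ and $f(u)$ are large, so $f$ is bounded above.
\end{proof}

\begin{lemma}\label{l:half}
On every limit, $D=\Ric+\frac12\id$ is a derivation, $\Tr D^2=\frac12\Tr D$, and $g_S^s=(e^{-sD})^*g_S$ for $s\ge0$.
\end{lemma}

\begin{proof}
Complete Ricci flows of bounded curvature are unique \cite{CZ}, so the claim is clear if $\sg$ is abelian. Otherwise $g_S^s$ is isometric to $e^{-s}(1+2c(e^s-1))g_S$. The equation $\partial_t\scal=2|\Ric|^2$ gives $c=|\Ric|^2/|\scal|$, and the derivative of this ratio along $g_S^s$ at $s=0$ is $c(1-2c)$. By \eqref{eq:Ric} and \eqref{eq:scal}, $c\le C_1|\scal|$, with $C_1$ depending only on $n$.

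Suppose that some non-abelian limit has $c=c_0\ne\frac12$. Take $0<\varepsilon<c_0/C_1$, and let $f(u)=|\Ric|^2/\max(\varepsilon,|\scal|)$, computed for $g^u$. Then $c_0$ is a limit value of $f$. Whenever $f(u_j)\to c_0$, the corresponding limit is non-abelian and has $c\ge c_0$. Hence it has $|\scal|>\varepsilon$ and $c=c_0$, and so $f'(u_j)\to c_0(1-2c_0)\ne0$. This contradicts Lemma~\ref{l:barrier} for $f$ or for $-f$.

Thus $c=\frac12$, which gives the first two claims. As $D$ is a derivation, all the metrics $(e^{-sD})^*g_S$ have the same Ricci operator. So they solve \eqref{eq:flow}, and the last claim follows by uniqueness.
\end{proof}

\subsection{The Einstein extension of a limit}
Suppose $D\ne0$, and put $P=D/\sqrt{\Tr D}$. By Lemma~\ref{l:half}, all the metrics of the $P$-deformation have the Ricci operator \eqref{eq:AN}, and $P$ is divergence free by the Bianchi identity. So the $P$-extension of $S$ is Einstein with constant $-\frac12$. It is the solvable group with Lie algebra $\hat\sg=\br e_0\ltimes\sg$, where $\ad_{e_0}=P$. If $D=0$, then $S$ is itself Einstein, and we put $\hat\sg=\sg$.

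By \cite{L1} and \cite[Theorems~4.10 and 4.14, Corollary~4.17]{Heb}, a solvable Einstein algebra $\hat\sg$ of negative scalar curvature has the following structure. The orthogonal complement of $\gn=[\hat\sg,\hat\sg]$ is abelian and acts by normal operators. If $\hat\xi$ is dual to $X\mapsto\Tr\ad_X$, then $\sym\ad_{\hat\xi}$ is positive definite on $\gn$. Up to scaling, its spectrum has finitely many possibilities in each dimension.

In our case $\gn\subset\sg$, and $\hat\xi=\xi+\sqrt{\Tr D}\,e_0$. A normal operator with real spectrum is symmetric. We therefore obtain an orthogonal decomposition $\sg=\ga\oplus\gn$ in which $\ga$ is abelian, contains $\xi$, and acts by symmetric operators commuting with $D$. The symmetric derivation
\begin{equation}\label{eq:E}
E=D+\ad_\xi
\end{equation}
vanishes on $\ga$ and is positive definite on $\gn$. Put $\sigma(S)=|E-\frac12\id|$. By (B), this is an isometry invariant.

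\begin{lemma}\label{l:sigma}
The number $\sigma(S)$ has only finitely many possible values, and it vanishes if and only if $\sg$ is abelian. If $\sg$ is not abelian, it is isomorphic to a bracket $\nu$ with $|m(\nu)|=1/(2\sigma(S))$.
\end{lemma}

\begin{proof}
Since $\ga$ acts symmetrically and $B(\gn,\sg)=0$, formula \eqref{eq:Ric} gives $\cM=\cM_\gn-\frac12B$, where $\cM_\gn$ is the operator of $\gn$ extended by zero. Multiply the brackets $[\ga,\gn]$ by $\sqrt2$. The resulting bracket $\nu$ is isomorphic to $\sg$, and
\[
\cM_\nu=\cM_\gn-B=\Ric+\ad_\xi=E-\tfrac12\id .
\]
As $E$ is a derivation of $\nu$, we have $\Tr(\cM_\nu E)=0$. Hence $\Tr E^2=\frac12\Tr E$, which fixes the scale of the spectrum of $E$. Also $\sigma(S)^2=|\cM_\nu|^2=-\frac12\Tr\cM_\nu$. All the claims follow.
\end{proof}

\subsection{Killing fields}
For a Killing field $X$, put $A_X=(\nabla X)_o$, $|X|=|X(o)|$ and $\|X\|^2=|X|^2+|A_X|^2$. If $X(o)=v$ and $Z(o)=z$, then
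\begin{equation}\label{eq:bracket}
[X,Z](o)=A_Zv-A_Xz,\qquad A_{[X,Z]}=R(v,z)-[A_X,A_Z].
\end{equation}
Fix $X$, and write $R_v=R(\cdot,v)v$ and $\iota(Z)=(z,A_Zv)$. Then \eqref{eq:bracket} gives
\begin{equation}\label{eq:L}
\iota([X,Z])=\cL_X\,\iota(Z)+(0,A_ZA_Xv),\qquad
\cL_X=\begin{pmatrix}-A_X&\id\\-R_v&-A_X\end{pmatrix}.
\end{equation}

The \emph{elliptic part} $\Phi_e$ of a real operator $\Phi$ acts as $\mathrm i\operatorname{Im}\lambda$ on the generalised eigenspace of each eigenvalue $\lambda$. It is the value at $\Phi$ of a real polynomial which depends only on the characteristic polynomial of $\Phi$. A linear map which intertwines two operators also intertwines their elliptic parts.

\begin{lemma}\label{l:geod}
Let $Y$ be a Killing field on a limit $S$, let $v=Y(o)$, and suppose $A_Yv=0$. Then $\ip{Dv}{v}\ge0$.

Suppose that equality holds. Let $\Phi$ be an operator on a finite-dimensional space $U$, and let $(\iota_1,\iota_2):U\to T_oS\oplus T_oS$ be a linear map which intertwines $\Phi$ and $\cL_Y$. Then
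\begin{equation}\label{eq:ell}
\iota_1\Phi_e=-A_Y\iota_1,\qquad \iota_1(\Phi-\Phi_e)^2=-R_v\iota_1 .
\end{equation}
\end{lemma}

\begin{proof}
For left-invariant fields $a\in\ga$ and $w\in\sg$, the Koszul formula gives $\nabla_aw=0$ and $\nabla_wa=-[a,w]$.

The orbit $\gamma$ of $Y$ through $o$ is a geodesic. Let $w(s)\in\sg$ be the left translate of $\dot\gamma(s)$. It lies in the compact orbit $\mathcal O$ of $v$ under the isometries fixing $o$. Since $D$ is invariant under isometries, \eqref{eq:E} gives
\[
\ip{Dv}{v}=\ip{Dw(s)}{w(s)}=\ip{Ew(s)}{w(s)}+\tfrac d{ds}\ip{w(s)}{\xi}.
\]
The function $\ip{w(s)}{\xi}$ is bounded. Averaging over long intervals, we obtain $\ip{Dv}{v}\ge\min_{w\in\mathcal O}\ip{Ew}{w}\ge0$.

In the case of equality, $\mathcal O$ meets $\ga$, so after applying an isometry we may assume $v\in\ga$. Then $R_v=-\ad_v^2\le0$. The right-invariant field $Y'$ with $Y'(o)=v$ is Killing, and $A_{Y'}w=\nabla_vw=0$ for all $w\in\sg$. Thus $Y-Y'$ generates isometries which fix $o$ and have differentials $e^{sA_Y}$. They also fix $v$, so $A_Y$ commutes with $R_v$. Therefore
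\[
\cL_Y=-\begin{pmatrix}A_Y&0\\0&A_Y\end{pmatrix}+\begin{pmatrix}0&\id\\-R_v&0\end{pmatrix}
\]
is a sum of commuting operators. The first is skew-symmetric. The second has square $\operatorname{diag}(-R_v,-R_v)$, and hence has real spectrum. So the first is the elliptic part of $\cL_Y$, and \eqref{eq:ell} follows.
\end{proof}

We regard $\g$ as an algebra of Killing fields on $M$. From now on $B$ is its Killing form, and norms refer to the metric $g^u$ under consideration. We will twice use the following elementary fact about operators on a Euclidean space:
\begin{equation}\label{eq:sym}
\Tr Q^2\ge0\quad\Longrightarrow\quad|Q|\le\sqrt2\,|\sym Q| .
\end{equation}

\begin{lemma}\label{l:killing}
\begin{enumerate}
\item[(a)] Let $S$ be the limit along $u_j$. After passing to a subsequence, there is a transitive Lie algebra $\mathfrak l$ of Killing fields on $S$ with the following property. Any $X_j\in\g$ with $\|X_j\|$ bounded subconverge to some $Y\in\mathfrak l$. The spectrum of $\ad_Y$ on $\mathfrak l$ consists of the limit of the spectra of $\ad_{X_j}$, together with zeros.
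\item[(b)] For all large $u$ and all $X\in\g$, we have $\|X\|^2\le C\bigl(|X|^2+\max(0,-B(X,X))\bigr)$.
\item[(c)] If $X$ and $Z$ lie in a subalgebra of $\g$ on which $\ad_Z$ has real spectrum, then $\|[Z,X]\|\le C|Z|\,\|X\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Along any curve, the pair $(X,\nabla X)$ satisfies a linear differential equation whose coefficients are given by the curvature. So $\|\cdot\|$-orthonormal bases of $\g$ subconverge smoothly to a basis of an algebra $\g_\infty$ of Killing fields on $S$, and the structure constants converge. Given $x\in S$, take elements of $G$ which move $o$ to the points corresponding to $x$. They subconverge to an isometry which moves $o$ to $x$ and normalises $\g_\infty$. So the normaliser of $\g_\infty$ in the isometry group of $S$ is transitive. Its Lie algebra $\mathfrak l$ contains $\g_\infty$ as an ideal, and the claim follows.

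(b) Otherwise there are $u_j\to\infty$ and $X_j$ with $\|X_j\|=1$, $|X_j|\to0$ and $\liminf B(X_j,X_j)\ge0$. The limit $Y$ has $Y(o)=0$ and $A_Y\ne0$. By \eqref{eq:bracket}, $\ad_Y$ is skew-symmetric on $(\mathfrak l,\|\cdot\|)$, and it is nonzero because $\mathfrak l$ is transitive. So $\Tr\ad_Y^2<0$, contrary to (a).

(c) By \eqref{eq:bracket}, the inner product of $[Z,W]$ and $W$ associated with $\|\cdot\|$ equals
\[
\ip{A_WZ(o)}{W(o)}+\ip{R(Z(o),W(o))}{A_W}.
\]
Its absolute value is at most $C|Z|\,\|W\|^2$. Now apply \eqref{eq:sym} to the restriction of $\ad_Z$ to the subalgebra.
\end{proof}

\section{Untwisting the flow. Proof of Theorem~\ref{th:twist}}\label{s:twist}

\subsection{The real shadow}
Since $M$ is contractible, $H$ is connected and is a maximal compact subgroup of $G$. Let $\gm$ be the $B$-orthogonal complement of its Lie algebra $\h$. We identify $\gm$ with $T_oM$. A group in the superscript denotes the set of fixed points.

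Let $F$ be the identity component of the Zariski closure of $\Ad G$, and let $\gf$ be its Lie algebra. Then $F$ acts on $\g$ by automorphisms, it acts trivially on the centre and on $\g/[\g,\g]$, and $[\gf,\gf]=\ad[\g,\g]$. Choose a maximal compact subgroup $K\supset\Ad H$ of $F$, with Lie algebra $\gk$.

We use standard facts which hold for the identity component of any real linear algebraic group \cite{OV}. The group $K$ is connected. We have $\gf=\gk\oplus\mathfrak b$, where $\mathfrak b$ is an algebraic subalgebra consisting of operators with real spectrum. The form $\Tr(QQ')$ is negative definite on $\gk$ and nonnegative on its orthogonal complement $\gk^\perp$.

Let $T$ be the identity component of the centre of $K$, and let $\gt$ be its Lie algebra.

\begin{lemma}\label{l:torus}
\begin{enumerate}
\item[(a)] We have $[\gk,\gk]\subset\ad\h$, so $K=\Ad(H)T$. The torus $T$ fixes $\h$ pointwise.
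\item[(b)] For every $X\in\g^K$, the elliptic part of $\ad_X$ lies in $\gt$. For some $X_0\in\g^K$, this elliptic part $J_0$ generates a dense subgroup of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The algebra $\gk'=\{X\in\g:\ad_X\in\gk\}$ contains $\h$ and has an invariant inner product. So $[\gk',\gk']$ is compact semisimple. It generates a compact subgroup of $G$ normalised by $H$, and hence lies in $\h$. As $[\gk,\gk]$ is semisimple and is contained in $\ad\g$, it equals $\ad[\gk',\gk']$.

For $Z\in\h$ and $\tau\in T$, we have $\ad_{\tau Z}=\ad_Z$. So $\tau\mapsto\tau Z-Z$ is a homomorphism from $T$ to the centre of $\g$. It is zero since $T$ is compact.

(b) A compact subgroup of $F$ which commutes with $K$ lies in $K$. The facts above, applied to the centraliser of $K$, therefore give $\gf^K=\gt\oplus\mathfrak d$, where $\mathfrak d$ is algebraic and consists of operators with real spectrum. As $\gt$ is central in $\gf^K$, the elliptic part of an element of $\gf^K$ is its projection to $\gt$.

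Let $\gt'$ be the Lie algebra of a subtorus of $T$, and suppose that it contains the projection of $\ad\g^K$. Since $\g=\g^K+[\g,\g]$, the algebraic subalgebra $\gt'+\mathfrak d+[\gf,\gf]$ contains $\ad\g$, and so it equals $\gf$. Taking $K$-invariants, we obtain $\gf^K\subset\gt'+\mathfrak d+\ad\g^K=\gt'+\mathfrak d$. Thus $\gt'=\gt$. There are only countably many subtori, so a generic $X_0\in\g^K$ has the required property.
\end{proof}

Let $\cA$ be the identity component of the pointwise stabiliser of $\h$ in $F$. It contains $T$, commutes with $\Ad H$ and preserves $\gm$, and we regard it as a subgroup of $\mathrm{GL}(\gm)$. As $M$ is simply connected, $\cA$ acts on $M$ by diffeomorphisms which fix $o$ and normalise $G$.

Let $\hat\g$ be the Lie algebra of vector fields on $M$ spanned by $\g$ and the generators of $T$. Define $\pi:\hat\g\to\gf$ by $\pi(Z)=\ad_Z|_\g$. A vector field which commutes with $\g$ and vanishes at $o$ is zero. So $\pi$ maps the isotropy algebra of $\hat\g$ isomorphically onto $\gk$.

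\begin{definition}
The \emph{real shadow} of $G/H$ is $\sg_0=\pi^{-1}(\mathfrak b)$.
\end{definition}

This subalgebra is complementary to the isotropy algebra. It is completely solvable, because $\hat\g/\g$ is abelian and the elements of $\mathfrak b$ have real spectrum. None of the choices made involves a metric.

Let $\cP$ be the space of $G$-invariant metrics on $M$. For a metric in $\cP^T$, the algebra $\sg_0$ consists of Killing fields, and so $S_0$ acts isometrically and simply transitively. Evaluation at $o$ thus embeds $(\cP^T,d)$ isometrically into the space of inner products on $\sg_0$. Let $\cP_0=\cA\cdot\cP^T$ be the set of metrics in $\cP$ which are invariant under $aTa^{-1}$ for some $a\in\cA$. Each of them is isometric to a left-invariant metric on $S_0$. As $d$ and $\cP_0$ are invariant under scaling, Theorem~\ref{th:twist} will follow from
\begin{equation}\label{eq:goal}
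d(g^u,\cP_0)\to0\qquad\text{as }u\to\infty .
\end{equation}

\subsection{Proof of Theorem~\ref{th:twist}}
Let $\mathcal C\subset\g^H$ be the adjoint orbit of $X_0$ under the identity component of the centraliser of $H$ in $G$. Consider the continuous function
\[
\ell(u)=\inf\nolimits_{X\in\mathcal C}|X|^2 .
\]
By \eqref{eq:bracket}, the derivative of $|X|^2$ in the direction $[W,X]$, $W\in\g^H$, is $-2\ip{W(o)}{A_XX(o)}$. The vector $A_XX(o)$ lies in $\gm^H$. Ekeland's principle on the centraliser therefore gives, for each $u$, a minimising sequence along which $A_XX(o)\to0$. We may assume that $\ip{D^uX(o)}{X(o)}$ converges along it, and we call the limit $\theta(u)$. By \eqref{eq:flow} and the curvature bounds,
\begin{equation}\label{eq:taylor}
\ell(u+s)\le\ell(u)-2s\theta(u)+Cs^2\ell(u)\qquad\text{for }0\le s\le1 .
\end{equation}
In particular, $\ell'_+\le-2\theta$.

Let $u_j\to\infty$, with limit $S$, and let $\Lambda_j\ge1$ be the maximum of $\|Z\|/|Z|$ on $\gm\setminus\{0\}$ at time $u_j$. Choose $X_j\in\mathcal C$ so far along the minimising sequence that $v_j=X_j(o)$ satisfies
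\begin{equation}\label{eq:choice}
|v_j|^2-\ell(u_j)\to0,\qquad \ip{D^{u_j}v_j}{v_j}-\theta(u_j)\to0,\qquad \Lambda_j|A_{X_j}v_j|\to0 .
\end{equation}
The spectrum of $\ad_{X_j}$ does not depend on $j$. So $\|X_j\|^2\le C(\ell(u_j)+1)$ by Lemma~\ref{l:killing}(b).

\begin{lemma}\label{l:bounded}
The function $\ell$ is bounded, and $\liminf_{u\to\infty}\theta(u)\ge0$.
\end{lemma}

\begin{proof}
Suppose $\ell(u_j)\to\infty$. By Lemma~\ref{l:killing}(a), the fields $X_j/\sqrt{\ell(u_j)}$ subconverge to some $Y\in\mathfrak l$ with $\ad_Y$ nilpotent. The vector $v=Y(o)$ has unit length, and $A_Yv=0$. By \eqref{eq:L}, the map $\iota$ intertwines $\ad_Y$ on $\mathfrak l$ with $\cL_Y$, and its first component is onto.

If $\ip{Dv}{v}=0$, then \eqref{eq:ell} shows that $R_v$ is nilpotent. This is impossible, since in that case $\Tr R_v=\ric(v,v)=-\frac12$. So $\ip{Dv}{v}>0$ by Lemma~\ref{l:geod}, and hence $\ell'_+(u_j)\to-\infty$. By Lemma~\ref{l:barrier}, $\ell$ is bounded.

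It follows that for any $u_j\to\infty$, the fields $X_j$ themselves subconverge. Lemma~\ref{l:geod}, applied to their limit, gives the second claim.
\end{proof}

From now on $X_j\to Y$ and $v=Y(o)$. Write $X_j=a_jX_0$ with $a_j\in\cA$, and let $K_j$, $T_j$, $J_j$ be the conjugates of $K$, $T$, $J_0$ by $a_j$. Then $J_j$ is the elliptic part of $\ad_{X_j}$. Put $\ell_0=2\sum(\operatorname{Re}\lambda)^2$, where $\lambda$ runs over the eigenvalues of $\ad_{X_0}$ on $\gm$, with multiplicity. We identify $\gm$ with $T_oS$ by the differentials of the maps which realise the convergence.

\begin{lemma}\label{l:skew}
If $\theta(u_j)\to0$, then $J_j\to-A_Y$ and $\ell(u_j)\to\ell_0$.
\end{lemma}

\begin{proof}
The space $\gm$ is the direct sum of the $\ad_{X_j}$-invariant subspaces
\[
U_0^j=\gm^{K_j},\qquad U_1^j=J_j(\gm^H),\qquad U_2^j=[\h,\gm].
\]
We first show that on each of them $\ad_{X_j}$ is bounded, uniformly in $j$, relative to the norm $|\cdot|$.

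Let $Z\in U_0^j$. Both $Z$ and $X_j$ lie in the subalgebra $\g^{K_j}$, on which $\ad_Z$ has real spectrum by Lemma~\ref{l:torus}(b). So $|[X_j,Z]|\le C|Z|$ by Lemma~\ref{l:killing}(c).

Let $Z\in U_1^j\oplus U_2^j$. Then $\ad_Z\in[\gk_j,\gf]$, so $\ad_Z$ is orthogonal to the centre $\gt_j$ of $\gk_j$ relative to the trace form. It is orthogonal to $\ad\h$ because $Z\in\gm$. Hence $\ad_Z\in\gk_j^\perp$, and $B(Z,Z)\ge0$. By \eqref{eq:bracket} and Lemma~\ref{l:killing}(b), we obtain $|[X_j,Z]|\le\|X_j\|\,\|Z\|\le C|Z|$.

We may therefore assume that $U_i^j\to U_i\subset T_oS$, and that the restrictions of $\ad_{X_j}$ converge to operators $\Phi_i$ on $U_i$. Their characteristic polynomials do not depend on $j$. So the restrictions of $J_j$ converge to $(\Phi_i)_e$.

By \eqref{eq:bracket}, the map $\iota$ associated with $X_j$ is $z\mapsto(z,(\ad_{X_j}+A_{X_j})z)$, so its restriction to $U_i^j$ also converges. The last term in \eqref{eq:L} has norm at most $\Lambda_j|Z|\,|A_{X_j}v_j|$, and it disappears in the limit by \eqref{eq:choice}. As $\ip{Dv}{v}=0$, Lemma~\ref{l:geod} gives
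\begin{equation}\label{eq:pieces}
(\Phi_i)_e=-A_Y|_{U_i},\qquad(\Phi_i-(\Phi_i)_e)^2=-R_v|_{U_i}.
\end{equation}

Thus the skew-symmetric operator $A_Y$ vanishes on $U_0$ and maps $U_1$ onto itself, so $U_0\perp U_1$. Both spaces are orthogonal to $U_2$, since $\gm^H\perp[\h,\gm]$ for every invariant metric. Hence $T_oS=U_0\oplus U_1\oplus U_2$, and $J_j\to-A_Y$ on the whole space. Taking traces in \eqref{eq:pieces}, we obtain $\frac12\ell_0=-\ric(v,v)=\frac12|v|^2$.
\end{proof}

Let $a\ne\ell_0$. By Lemmas~\ref{l:bounded} and \ref{l:skew}, any sequence with $\ell(u_j)\to a$ has a subsequence along which $\theta$ has a positive limit. By Lemma~\ref{l:barrier}, there is no such sequence. So $\ell(u)\to\ell_0$. Now \eqref{eq:taylor} gives $\limsup\theta\le Cs$ for every $s\in(0,1]$, and hence $\theta(u)\to0$.

Thus Lemma~\ref{l:skew} applies to a subsequence of every sequence $u_j\to\infty$. The operators $J_j$ are semisimple, have a fixed spectrum, and converge to a skew-symmetric operator. So their complex eigenspaces become mutually orthogonal in the limit. The elements of $T_j$ act on these eigenspaces by scalars of modulus one. Therefore the distance from $g^{u_j}$ to its average over $T_j$ tends to zero. That average belongs to $\cP_0$, which proves \eqref{eq:goal}. \qed

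\section{The limit soliton. Proofs of Theorems~\ref{th:main} and \ref{th:limit}}\label{s:unique}

\subsection{Comparison of the metrics}
Choose $\bar g^u\in\cP_0$ with $d(g^u,\bar g^u)\to0$. Represent $\bar g^u$ by an inner product on $\sg_0$, and let $\mu^u$ be the bracket of $\sg_0$ in an orthonormal basis. So far the two metrics are only $C^0$-close, and the torus preserving $\bar g^u$ depends on $u$. The next two lemmas deal with these points.

\begin{lemma}\label{l:compare}
Let $S$ be the limit along $u_j$. Then the brackets $\mu^{u_j}$ are bounded, and each of their limit points is isometrically isomorphic to $\sg$. Moreover, $|\ric(g^{u_j})-\ric(\bar g^{u_j})|\to0$.
\end{lemma}

\begin{proof}
A limit of completely solvable brackets is completely solvable. For such brackets the exponential coordinates are global, and the metric in these coordinates depends smoothly on the bracket. So convergence of brackets implies pointed smooth convergence of the groups.

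Suppose $|\mu^{u_j}|\to\infty$, and multiply both metrics by $|\mu^{u_j}|^2$. The rescaled $g^{u_j}$ converge to the Euclidean space. By \eqref{eq:scal}, the rescaled $\bar g^{u_j}$ subconverge to a space with $\scal\le-\frac14$. The bi-Lipschitz constants of the identity map of $M$ tend to one, so the two limits are isometric, a contradiction.

So we may assume that $\mu^{u_j}$ converges to the bracket of a group $\bar S$. The identity map of $M$ gives maps $\psi_j$ from larger and larger domains of $\bar S$ to $S$. They subconverge locally uniformly to an isometry $\psi:\bar S\to S$, and the claim about limit points follows from (B).

In local coordinates, the differentials $d\psi_j$ are bounded and converge weakly to $d\psi$. Their norms converge uniformly to $\sqrt n=|d\psi|$. Hence $d\psi_j\to d\psi$ in $L^2_{\rm loc}$. It follows that the difference of the two Ricci tensors, pulled back to $\bar S$, tends to zero in $L^1_{\rm loc}$. Both tensors are $G$-invariant, so the norm of their difference is constant in space, and it tends to zero.
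\end{proof}

For $g_1,g_2\in\cP_0$, let $\rho(g_1,g_2)$ be the infimum of the distances between inner products on $\sg_0$ which represent their isometry classes. By (B), each class is one orbit of $\operatorname{Aut}(\sg_0)$, so $\rho$ satisfies the triangle inequality. It is invariant under simultaneous scaling.

\begin{lemma}\label{l:switch}
If $g_j,g'_j\in\cP_0$ and $d(g_j,g'_j)\to0$, then $\rho(g_j,g'_j)\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Acting by $\cA$, we may assume $g_j\in\cP^T$. All norms refer to $g_j$.

Let $\mathfrak A$ be the Lie algebra of $\cA$. It commutes with $[\gk,\gk]$ by Lemma~\ref{l:torus}(a), so $\mathfrak A=\gt\oplus(\mathfrak A\cap\gk^\perp)$. Some $\cA$-conjugate $J'_j$ of $J_0$ is skew-symmetric for $g'_j$. Hence $J'_j$ is bounded and $|\sym J'_j|\to0$. By \eqref{eq:sym}, the $\gk^\perp$-component of $J'_j$ tends to zero. The norm on $\gt$ does not depend on $j$, so we may assume that $|J'_j-I|\to0$ for some $I\in\gt$. Then $I$ has the same spectrum as $J_0$.

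Consider the map
\[
[I,\mathfrak A]\times\ker(\ad_I|_{\mathfrak A})\to\mathfrak A,\qquad(W,Q)\mapsto e^W(I+Q)e^{-W}.
\]
The operator $\ad_I$ is skew-symmetric for every $j$. So the differential of this map at the origin has an inverse bounded independently of $j$. Its second derivatives near the origin are also uniformly bounded. By the inverse function theorem, $J'_j=e^{W_j}(I+Q_j)e^{-W_j}$ with $|W_j|+|Q_j|\to0$.

The operator $I+Q_j$ is semisimple, commutes with $I$ and has the same spectrum as $I$. Hence $Q_j=0$ for large $j$. So $I$ is conjugate to $J_0$, and it too generates a dense subgroup of $T$. Therefore $(e^{W_j})^*g'_j\in\cP^T$. This metric is isometric to $g'_j$, and its distance from $g_j$ tends to zero.
\end{proof}

\begin{lemma}\label{l:speed}
The number $\sigma=\sigma(S)$ is the same for all limits $S$, and
\[
\limsup\nolimits_{u\to\infty}\rho(e^u\bar g^u,e^{u+1}\bar g^{u+1})\le\sigma .
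\]
\end{lemma}

\begin{proof}
Let $f(u)=|\Ric+\sym\ad_\xi|$, computed for the bracket $\mu^u$. Let $S$ be the limit along $u_j$. By Lemma~\ref{l:half}, the metrics $g_S^s$, $s\ge0$, are all isometric. So Lemma~\ref{l:compare} gives $f(u_j+s_j)\to\sigma(S)$ for any $s_j\in[0,1]$. Thus the oscillation of $f$ on $[u,u+1]$ tends to zero, and by Lemma~\ref{l:sigma} so does the distance from $f(u)$ to a fixed finite set. Hence $f$ converges, which proves the first claim.

Write $\bar g_j=\bar g^{u_j}$, and let $\Ric_j$ be its Ricci operator. The deformed metric
\[
\tilde g_j=(e^{-\Ric_j-\frac12\id})^*\bar g_j
\]
is invariant under all isometries of $\bar g_j$, so it lies in $\cP_0$. By Lemmas~\ref{l:half} and \ref{l:compare}, we have $d(\tilde g_j,g^{u_j+1})\to0$. Then $\rho(\tilde g_j,\bar g^{u_j+1})\to0$ by Lemma~\ref{l:switch}.

Regard $\bar g_j$ and $\tilde g_j$ as inner products on $\sg_0$, and let $\xi_j$ be the vector $\xi$ of $\bar g_j$. The automorphism $e^{-\ad_{\xi_j}}$ pulls $e\,\tilde g_j$ back to $(e^{-\Ric_j}e^{-\ad_{\xi_j}})^*\bar g_j$. By Lemma~\ref{l:compare}, in suitable orthonormal bases the operators in the parentheses subconverge to
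\[
e^{-\Ric}e^{-\ad_\xi}=e^{-(E-\frac12\id)} .
\]
So $\limsup\rho(\bar g_j,e\,\tilde g_j)\le\sigma$, and the second claim follows.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:main} and \ref{th:limit}}
If $\sg_0$ is abelian, then every limit is Euclidean by Lemma~\ref{l:compare}. Suppose that it is not abelian.

For an inner product $q$ on $\sg_0$, let $\mu$ be the bracket in a $q$-orthonormal basis. Put $\varphi(q)=\log|\mu|$ and $\beta(q)=|m(\mu)|$. Let $P$ be symmetric, with eigenvalues $p_i$, and let $\mu_{ij}^k$ be the structure constants in an orthonormal basis of its eigenvectors. Along the $P$-deformation,
\[
\varphi((e^{sP})^*q)=\tfrac12\log\sum\nolimits_{i,j,k}e^{2s(p_k-p_i-p_j)}(\mu_{ij}^k)^2 .
\]
This is a convex function of $s$, and its derivative at $s=0$ is at least $-\beta(q)|P|$. Therefore, for any inner product $q'$,
\begin{equation}\label{eq:convex}
\varphi(q')\ge\varphi(q)-\beta(q)\,d(q,q') .
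\end{equation}

Fix $q$, and let $k$ be a large integer. By Lemma~\ref{l:speed} and (B), the metric $e^k\bar g^k$ is represented by an inner product $q_k$ with $d(q,q_k)\le k\sigma+o(k)$. By Lemma~\ref{l:compare},
\[
\varphi(q_k)=\log|\mu^k|-k/2\le C-k/2 .
\]
Substituting into \eqref{eq:convex} and letting $k\to\infty$, we obtain
\begin{equation}\label{eq:final}
\beta(q)\,\sigma\ge\tfrac12\qquad\text{for every }q .
\end{equation}

In particular $\sigma>0$, so no limit is flat. Let $S$ be any limit. By Lemma~\ref{l:compare}, the bracket $\nu$ of Lemma~\ref{l:sigma} lies in the closure of the $\mathrm{GL}(n,\br)$-orbit of the bracket of $\sg_0$. By \eqref{eq:final}, we have $|m(\nu)|=1/(2\sigma)\le\beta(q)$ for every $q$. So $\nu$ minimises $|m|$ among the nonzero points of that closure, and $\sg$ is the optimal degeneration of $\sg_0$.

A solvable group carries at most one solvsoliton up to isometry and scaling \cite[Theorem~5.1]{L2}, and Lemma~\ref{l:half} fixes the scale. Thus all limits of all $G$-invariant flows are isometric to one space $S_\infty$. By (A), every sequence of times tending to infinity has a subsequence along which $(M,t^{-1}g(t),o)\to S_\infty$. Hence the whole family converges. \qed

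\subsection{Proof of Corollary~\ref{cor}}
(a) Apply Theorem~\ref{th:main} to the self-similar flow which starts at the soliton.

(b) If $S_\infty$ is flat, then $\sg_0$ is abelian, and so the metrics in $\cP^T$ are flat. Conversely, a flat invariant metric is a stationary flow, and its limit is flat.

(c) Here $\gf=\ad\g$, so $\hat\g$ is the direct sum of $\g$ and the abelian ideal $\ker\pi$. Taking for $\mathfrak b$ an Iwasawa subalgebra, we obtain $\sg_0\cong\mathfrak b\oplus\ker\pi$. The product metric in the statement is a left-invariant soliton on $S_0$, with $c=\frac12$. The group $S_0$ has real shadow $\sg_0$, so by Theorem~\ref{th:limit} it has the same limit as $G/H$. The claim now follows from (a). \qed

\end{document}
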